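\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bE}{\mathbf E}
\newcommand{\bh}{\mathbf h}
\newcommand{\hU}{\widehat U}
\newcommand{\hUp}{{\widehat U'}{}}
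\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\Dsg}{\mathrm D_{\mathrm{sg}}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}

\title[Reconstruction from the structure sheaf orthogonal]{Every Fano manifold is determined by the orthogonal to its structure sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; Secondary 14J45, 13D09.}
\keywords{Derived categories, Fano manifolds, Perry's conjecture, singularity categories.}

\begin{document}

\begin{abstract}
We prove Perry's conjecture: a smooth complex Fano manifold $X$ is
determined by the category $\OO_X^\perp$. Nothing is assumed about the
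anticanonical system. In dimension at least three we show that every
Fourier--Mukai equivalence $\OO_X^\perp\simeq\OO_Y^\perp$ is induced by an
isomorphism $X\simeq Y$, up to a shift and a power of the Serre functor.
If $\dim Y\ge\dim X$, only $X$ need be assumed Fano.
\end{abstract}

\maketitle

\section{Introduction}

Bondal and Orlov recovered a Fano manifold $X$ from $\Db(X)$ and described
all autoequivalences of this category \cite{BO}. Since $\OO_X$ is
exceptional, there is a semiorthogonal decomposition
\[
 \Db(X)=\langle\OO_X^\perp,\OO_X\rangle,\qquad
 \OO_X^\perp=\{F\in\Db(X)\mid\RG(X,F)=0\},
\]
and both questions can be asked for the smaller category $\OO_X^\perp$.
What this category forgets is the \emph{gluing object} $G_X=\iota^!\OO_X$,
where $\iota^!$ is right adjoint to the inclusion. Perry conjectured that
$X$ can be recovered nonetheless; see \cite[Conjecture 1.1]{Ma} and
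\cite[Conjecture 1.4]{LZ}.

\begin{conjecture}[Perry]\label{conj:perry}
Two smooth complex Fano manifolds $X$ and $Y$ are isomorphic whenever
there is an enhanced equivalence $\OO_X^\perp\simeq\OO_Y^\perp$.
\end{conjecture}

Enhanced equivalences are $\C$-linear Morita equivalences of the standard
dg enhancements, that is, equivalences of Fourier--Mukai type. Ma
\cite{Ma} proved the conjecture for very ample anticanonical bundles and
asked whether this hypothesis can be removed. We remove it, and we also
determine the equivalences. Let $S_Y$ be the Serre functor of $\OO_Y^\perp$.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex Fano manifold of dimension $n\ge3$, and let $Y$
be a smooth connected complex projective variety with $\OO_Y$ exceptional.
Assume that $Y$ is Fano or that $\dim Y\ge n$. Then every enhanced
equivalence $\Phi\colon\OO_X^\perp\to\OO_Y^\perp$ has the form
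\[
 \Phi\simeq S_Y^{m}\circ\varphi_*[l]
\]
for an isomorphism $\varphi\colon X\to Y$ and integers $m,l$.
\end{theorem}

Together with the known case of surfaces, this settles the conjecture.

\begin{corollary}\label{cor:perry}
Conjecture \ref{conj:perry} holds in all dimensions.
\end{corollary}

\begin{corollary}\label{cor:aut}
Let $X$ be a smooth complex Fano manifold of dimension at least three. The
group of enhanced autoequivalences of $\OO_X^\perp$ is generated by
$\Aut(X)$, the Serre functor and the shift. It is isomorphic to
$\Aut(X)\times\Z^2$ if the anticanonical ring of $X$ is not a hypersurface
ring.
\end{corollary}

\begin{remark}
Since $\varphi_*G_X\simeq G_Y$, Theorem \ref{thm:main} proves
\cite[Conjectures 5.1 and 5.2]{Ma} for the pairs $(X,Y)$ that it covers.
The structure sheaves may be replaced by arbitrary line bundles, by
twisting. For other exceptional sheaves, which are allowed in
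\cite[Theorem 1.2]{Ma}, we do not remove very ampleness; see Section
\ref{sec:further}.
\end{remark}

The proof takes place in the graded singularity category of the
anticanonical ring, where $G_X$ becomes the residue field. An equivalence
can be used to compare the two rings only in low degrees. The symmetry of
the Hilbert series guarantees that this comparison reaches the
\emph{first relation}, unless the rings are hypersurfaces. That one
relation produces operators $h,u$ with $[h,u]=1$, and these force the
equivalence to preserve the residue field.

Throughout, $k=\C$. Rings and modules are graded by \emph{weight}, with
$M(j)_m=M_{m+j}$, and \emph{degree} means cohomological degree. We write
$M^i_j$ for the part of degree $i$ and weight $j$. Only the degree affects
signs, and $[\ ,\ ]$ is the graded commutator.

\subsection{Related Work}
The closest results are those of Ma and of Lin--Zhang. Ma
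\cite[Theorem 1.2 and Corollary 1.3]{Ma} treats very ample anticanonical
bundles. Lin and Zhang obtain this case independently. They also prove
Conjecture \ref{conj:perry} in dimension $n\ge3$ when both anticanonical
bundles are globally generated and the projective dual of one anticanonical
image is a hypersurface \cite[Theorem 1.5]{LZ}, and when $|-qK|$ embeds
both varieties with equations of degree at most $(n-1)/q$
\cite[Theorem 1.8]{LZ}. The main tool of both papers is the discriminant of
$|-K_X|$. Our argument does not even require $|-K_X|$ to be nonempty.

For hypersurfaces and weighted hypersurfaces, see \cite{HR,Pir,LZS,Lin}.
The idea of detecting sections of low degree by natural transformations
comes from these works and from \cite{Ma,LZ}. The case of del Pezzo
surfaces is due to Lin--Zhang \cite{LZS}, Elagin \cite{Ela} and
Lin--Rampazzo--Zhang; see the account in \cite[Section 1.4]{LZ}.

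On the algebraic side we use Orlov's theorem on graded singularity
categories \cite{Orl}, Buchweitz's complete resolutions \cite{Buc}, and the
operators and higher homotopies of Eisenbud \cite{Eis}. The stable
cohomology of the residue field, including the sequence \eqref{eq:les} and
the role of torsion, was studied by Avramov and Veliche \cite{AV}. Lemma
\ref{lem:recognition} is modelled on the classical fact that a coherent
sheaf with a connection is locally free.

\section{Anticanonical rings}

Let $X$ be a smooth connected projective variety of dimension $n\ge1$ with
$\OO_X$ exceptional. Put $\cA_X=\OO_X^\perp$ and $L=\omega_X^{-1}$. The
functor
\[
 \rho\colon\Db(X)\to\cA_X,\qquad
 \rho F=\cone\bigl(\RG(F\otimes L)\otimes\OO_X\to F\otimes L\bigr),
\]
restricts to $S_X^{-1}[n]$ on $\cA_X$; see \cite[proof of Lemma 2.1]{Ma}.
The gluing object lies in a triangle $\omega_X[n-1]\to G_X\to\OO_X$.

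Until Lemma \ref{lem:dimension} we assume that $X$ is Fano. Set
$R=\bigoplus_{m\ge0}H^0(X,L^m)$ and $\fm=R_{>0}$. This ring is regular away
from $\fm$. By Kodaira vanishing and Serre duality it is Gorenstein of
dimension $n+1$, with $\RHom_R(k,R)\simeq k(1)[-n-1]$, and
\begin{equation}\label{eq:hilbert}
 \sum_m(\dim R_m)z^m=\frac{\mathsf p(z)}{(1-z)^{n+1}},\qquad
 \mathsf p(z)=z^n\mathsf p(1/z),\qquad \mathsf p(1)=(L^n)\ge1,
\end{equation}
for a polynomial $\mathsf p$.

Let $\Dsg(R)$ be the bounded derived category of finitely generated graded
$R$-modules modulo perfect complexes. By \cite{Buc}, it is the homotopy
category of the dg category of \emph{complete resolutions}, that is, acyclic
complexes of finitely generated graded free modules. It is also the stable
category of maximal Cohen--Macaulay modules. Every object has a
\emph{minimal} complete resolution, whose differential has entries in $\fm$.
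We write $K(\,\cdot\,)$ for Koszul complexes over $R$.

\begin{lemma}\label{lem:orlov}
There is an enhanced equivalence $\Gamma\colon\cA_X\to\Dsg(R)$ such that
$\Gamma(G_X)\simeq k[-1]$. It identifies the Serre functor with $(-1)[n]$
as an enhanced functor.
\end{lemma}

\begin{proof}
Put $\Gamma(F)=\bigoplus_{m\ge0}\RG(F\otimes L^m)$. By
\cite[Theorem 2.5 and its proof]{Orl}, with Gorenstein parameter $1$, this
dg functor induces an equivalence $\Db(X)/\langle\OO_X\rangle\to\Dsg(R)$.
For $F\in\cA_X$, the natural maps
$\Gamma(\rho F)\leftarrow\Gamma(F\otimes L)\to\Gamma(F)(1)$ have perfect
cones, so $\Gamma\rho\simeq(1)\Gamma$. The cohomology modules of
$\Gamma(\omega_X)$ are $R(-1)$ in degree $0$ and $k$ in degree $n$. Hence
$\Gamma(G_X)\simeq\Gamma(\omega_X)[n-1]\simeq k[-1]$.
\end{proof}

In particular, $\Dsg(R)$ is a nonzero Krull--Schmidt category. The next
lemma is a version for morphisms of a standard fact; compare
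\cite[Appendix A]{KMV}.

\begin{lemma}\label{lem:length}
For every morphism $\beta$ of $\Dsg(R)$, there is a homomorphism $\alpha$ of
modules of finite length which is isomorphic in $\Dsg(R)$ to a finite
direct sum of morphisms $\beta(j)[i]$, one of them being $\beta$. In
particular, the objects $k(j)$ generate $\Dsg(R)$ as a thick subcategory.
\end{lemma}

\begin{proof}
Represent $\beta$ by a homomorphism $M_1\to M_2$ of maximal Cohen--Macaulay
modules and by a chain map $T_1\to T_2$ of their complete resolutions.
As the singularity is isolated, some homogeneous regular sequence
$y_0,\dots,y_n$ acts null-homotopically on $T_1$ and $T_2$. Let $y$ be one
of its members, with null-homotopies $\eta_1,\eta_2$. Split
$T_i\otimes K(y^2)$ by means of $y\eta_i$. Then $\beta\otimes K(y^2)$ is a
triangular matrix. Its diagonal entries are $\beta$ and a shifted twist of
$\beta$, and the remaining entry is $\pm y(\eta_2\beta-\beta\eta_1)$. This
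entry is $y$ times a chain map, so it is null-homotopic. Thus we can take
$\alpha=\beta\otimes K(y_0^2,\dots,y_n^2)$, which is the reduction of
$M_1\to M_2$ modulo $(y_0^2,\dots,y_n^2)$.
\end{proof}

Choose a minimal presentation $R=P/I$, with $P=k[x_1,\dots,x_N]$,
$\fn=P_{>0}$ and $I\subset\fn^2$. Let $f_i\in R$ be the image of $x_i$, and
let $j_1\le\dots\le j_N$ be the weights of these \emph{generators}. Since
$R$ is singular, $N\ge n+2$. We call $R$ a \emph{hypersurface} if $N=n+2$,
or equivalently if $I$ is principal. Set
\begin{equation}\label{eq:notation}
 e=\min\{m\mid I_m\ne0\},\qquad t=j_1+\dots+j_n-1,\qquad s=t+j_{n+1}.
\end{equation}
Let $U=\Ext_R(k,k)$, and let $\hU$ be the bigraded algebra with
$\hU^i_j=\Hom_{\Dsg(R)}(k,k(j)[i])$.

\begin{lemma}\label{lem:stable}
For $j>0$ one has $\hU^i_j\simeq\Tor^R_{n-i}(k,k)_{j+1}$. If $n\ge3$, the
following also hold.
\begin{enumerate}
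\item For $i,j\le0$ one has $\hU^i_j=0$, except that $\hU^0_0=k$.
\item Let $p\ge0$ and $0<j<e+n+p-3$. Then
$\hU^{-p}_j\simeq\Lambda^{n+p}(\fm/\fm^2)_{j+1}$, and $\hU^{n+p}_{-j-1}$ is
spanned by products of $n+p$ distinct members of any homogeneous basis of
$U^1$.
\item The ring $R$ is a hypersurface if and only if the numbers
$\dim\hU^i$ are bounded. If it is not, then $k\simeq k(j)[i]$ in $\Dsg(R)$
only for $i=j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the minimal free resolution of $k$. The fibre of a
quasi-isomorphism $F\to F^\vee(-1)[n+1]$ is a complete resolution of $k$.
Applying $\Hom_R(-,k)$ gives exact sequences
\begin{equation}\label{eq:les}
 \Tor^R_{n+1-i}(k,k)_{j+1}\to U^i_j\to\hU^i_j\to
 \Tor^R_{n-i}(k,k)_{j+1}\to U^{i+1}_j.
\end{equation}
The space $\Tor_i^R(k,k)$ has weights $\ge i$, and its dual $U^i$ has
weights $\le-i$. This gives the first assertion and (a). It also gives
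$U_j=\hU_j$ for $j\le-2$.

The terms of the bar complex that compute $\Tor_i^R(k,k)_m$ involve only
$R_{\le m-i+2}$. So if $m-i+2<e$, the algebra map from $U$ to the exterior
algebra $\Ext_P(k,k)$ is bijective in degree $i$ and weight $-m$. Taking
$i=n+p$ and $m=j+1$ proves (b).

The Betti numbers of $k$ are bounded exactly for hypersurfaces
\cite[Remarks 8.1.1]{Avr}, so \eqref{eq:les} gives the first part of (c).
An isomorphism $k\simeq k(j)[i]$ makes $\hU$ periodic. If $R$ is not a
hypersurface, this forces $i=0$. Then $j=0$, because
$0<\dim\hU^0<\infty$.
\end{proof}

For $n\ge3$, parts (a) and (b) give
\begin{equation}\label{eq:vanishing}
 \hU^0_j=0\quad\text{for }0\ne j<\min\{e,t\},\qquad
 \hU^{-1}_j=0\quad\text{for }j<\min\{e+1,s\}.
\end{equation}
The next lemma controls the weights up to $e$ that lie outside these ranges.

\begin{lemma}\label{lem:weights}
Let $n\ge3$ and put $w=j_{n+2}$.
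\begin{enumerate}
\item If $e\ge t$, then $j_{n+1}<t$.
\item If $R$ is not a hypersurface, no generator has weight $j$ with $t<j<e$.
\item If $R$ is not a hypersurface and $e\ge s$, then $2w\le s$, and no
generator has weight $j$ with $w<j<e$. If moreover $e>s$, then
$j_{n+3}\ge e$ and $w<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[j]=1+z+\dots+z^{j-1}$. Modulo $z^e$, the series \eqref{eq:hilbert}
equals $\prod_i(1-z^{j_i})^{-1}$.

\smallskip\noindent
\emph{Step 1: Proof of \textup{(a)}.}
Suppose that $e\ge t$ and $j_{n+1}\ge t$. The polynomial
$\mathsf p\cdot[j_1]\cdots[j_n]$ is palindromic of degree $t+1$ and is
congruent to $1-z$ modulo $z^t$. Since $t\ge2$, it equals
$1-z-z^t+z^{t+1}$. This vanishes at $z=1$, contrary to \eqref{eq:hilbert}.

For the remaining steps, put
\[
 g=\sum_m g_mz^m=\mathsf p\cdot[j_1]\cdots[j_{n+1}],\qquad
 \text{so that}\qquad g_m=g_{s-m},\quad g(1)=(L^n)\,j_1\cdots j_{n+1}.
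\]
By a \emph{monomial} we mean a monomial in $x_{n+2},\dots,x_N$. For $m<e$,
the coefficient $g_m$ is the number of monomials of weight $m$.

\smallskip\noindent
\emph{Step 2: If $e\ge s$ and $w\ge s$, then $R$ is a hypersurface.}
Here $g=1+z^s$, so $(L^n)\,j_1\cdots j_{n+1}=2$. Thus the pair
$((L^n),h^0(L))$ is $(2,n+1)$ or $(1,n)$. Fujita's inequality
$\dim\operatorname{Bs}|L|<n+(L^n)-h^0(L)$ for ample line bundles
\cite{Fuj} shows that $\operatorname{Bs}|L|$ is finite. Hence the Koszul
complex $\cK$ of the sections $f_1,\dots,f_{n+1}$ on $X$ has finite support.

The terms of $\cK\otimes L$ have cohomology only in degrees $0$ and $n$.
The $H^0$-row is the weight $1$ part of $K(f_1,\dots,f_{n+1})$, and the
$H^n$-row is dual to its weight $s-1$ part. Both are exact, since $R$
agrees with $k[x_1,\dots,x_{n+1}]$ in weights below $s$. So
$\RG(\cK\otimes L)=0$, and $\cK$ is acyclic. The sections therefore have no
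common zero, and they form a regular sequence in $R$. The quotient has
Hilbert series $1+z^s$, whence $N=n+2$.

\smallskip\noindent
\emph{Step 3: Proof of \textup{(b)}.}
Suppose that a generator has weight $j$ with $t<j<e$. By (a) we have
$j>j_{n+1}$, so $g_{s-j}=g_j>0$. As $s-j<j_{n+1}\le w$, this forces $j=s$.
Thus $e>s$, and $w<s$ by Step 2. Since $g_{s-w}=g_w>0$, some monomial of
weight $s$ is a proper multiple of $x_{n+2}$. The generator is a second
monomial of weight $s$, which contradicts $g_s=1$.

\smallskip\noindent
\emph{Step 4: Proof of \textup{(c)}.}
By Step 2 we have $w<s$, and $g_{s-w}=g_w>0$ gives $s-w\ge w$. For $w<m<s$,
multiplication by $x_{n+2}$ gives
\[
 g_{m-w}\le g_m=g_{s-m}\le g_{s-m+w}=g_{m-w}.
\]
So every monomial of weight $m$ is divisible by $x_{n+2}$, and no generator
has weight $m$. This finishes the case $e=s$.

If $e>s$, then also $1\le g_w=g_{s-w}\le g_s=1$, and $g_m=0$ for $m>s$.
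Hence $j_{n+3}\ge e$ and $g=1+z^w+z^{2w}+\dots+z^s$. It follows that
\[
 1+s/w=g(1)\ge j_1\cdots j_{n+1}\ge1+\sum_{i\le n+1}(j_i-1)=1+s-n.
\]
If $w\ge n$, then $s\ge2n$ and $s-n\ge s/2>s/w$, a contradiction.
\end{proof}

We now drop the assumption that $X$ is Fano. Call an integer $d$
\emph{contracting} for $\cA_X$ if, for all $A,B\in\cA_X$, the top degree of
the cohomology of $\RHom(A,S_X^{-m}B[md])$ tends to $-\infty$ as
$m\to\infty$. This property is invariant under equivalences.

\begin{lemma}\label{lem:dimension}
No integer $d<n$ is contracting for $\cA_X$. The integer $n$ is contracting
if and only if $X$ is Fano.
\end{lemma}

\begin{proof}
Let $B\in\cA_X$ be the ideal sheaf of a point. Let $A$ be the image, under
the left adjoint of $\cA_X\subset\Db(X)$, of a vector bundle generating
$\Db(X)$. The complex $\rho^mB$ is nonzero and lies in degrees $\ge-m$, so
the same is true of $\RHom(A,\rho^mB)$. Since
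$S_X^{-m}B[md]=\rho^mB[m(d-n)]$, the first assertion follows.

Let $X$ be Fano. By Lemmas \ref{lem:orlov} and \ref{lem:length}, it suffices
to see that the top degree of $\hU_m$ tends to $-\infty$. This follows from
Lemma \ref{lem:stable}, as each $\Tor_i^R(k,k)$ is finite-dimensional.

Conversely, suppose that $n$ is contracting. The Dolbeault complexes form a
commutative dg algebra $\cR=k\oplus\bigoplus_{m\ge1}A^{0,\bullet}(X,L^m)$.
It acts on $M(F)=\bigoplus_{m\ge1}\RG(F\otimes L^m)$ for every
$F\in\Db(X)$. Iterating the triangle
$\RG(F\otimes L)\otimes\cR(-1)\to M(F)\to M(\rho F)(-1)$ gives
\begin{equation}\label{eq:tor}
 \bigl(M(F)\otimes^{\mathrm L}_{\cR}k\bigr)_m\simeq
 \RG(\rho^{m-1}F\otimes L)\qquad(m\ge1).
\end{equation}
By hypothesis, the top degree of this complex tends to $-\infty$.

Choose a minimal model $(\Sym Z,d)\to\cR$, constructed weight by weight.
Here $Z$ has positive weights, $\Sym$ is the free graded-commutative
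algebra, and $dZ\subset\Sym^{\ge2}Z$. As in rational homotopy theory
\cite{FHT}, $k\otimes^{\mathrm L}_\cR k\simeq\Sym(Z[1])$. By \eqref{eq:tor}
for $F=\OO_X$, the space $Z$ has no elements of positive odd degree.

Suppose that $Z$ has a nonzero element $x$ of positive even degree, and
take one of least weight. Then $dx=0$, since the generators of smaller
weight have degrees $\le0$. The projection $\Sym Z\to k[x]$ along a
homogeneous complement of $x$ is a chain map, since $Z$ vanishes in positive
odd degrees. So all powers of $x$ are nonzero in $H(\cR)$, although
$H^{>n}(\cR)=0$. Therefore $Z^{>0}=0$, and $\cR$ is quasi-isomorphic to the
ring $H^0(\cR)$.

Next apply \eqref{eq:tor} to the structure sheaf of a point $y$. It shows
that $\bigoplus_{m\ge1}L^m|_y$ is finitely generated over $H^0(\cR)$. Thus a
section of some positive power of $L$ is nonzero at $y$, and $L$ is
semiample. If $L$ is not ample, there is a nonconstant map $\nu\colon C\to X$
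from a smooth projective curve with $\nu^*L$ torsion. A general line bundle
$\xi$ of degree $g(C)-1$ has $\RG(\xi\otimes\nu^*L^m)=0$ for all $m$. Then
$B=\nu_*\xi$ lies in $\cA_X$, and $\rho^mB\simeq B\otimes L^m\simeq B$ for
infinitely many $m>0$. This contradicts the hypothesis.
\end{proof}

\section{Generators and the first relation}\label{sec:relation}

In this section and the next, $R$ and $R'$ are the anticanonical rings of
two Fano manifolds of the same dimension $n\ge3$, and
$\Phi\colon\Dsg(R')\to\Dsg(R)$ is an enhanced equivalence. Primes refer to
$R'$. Let $(T,d)$ be the minimal complete resolution of $\Phi(k)$, and let
\[
 E=\bigoplus_j\Hom^\bullet_R(T,T(j))
\]
be its endomorphism dg algebra, with differential $[d,-]$. For $B=R'$ or
$P'$, define $E\hot B$ by $(E\hot B)^i_j=\prod_{b\ge0}E^i_{j-b}\otimes_kB_b$.

A \emph{deformation} of $T$ is an element $\delta\in(E\hot R')^1_0$ with
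constant term $d$ and with $\delta^2=0$. It determines the following data.
\begin{itemize}
\item For each $R'$-module $M$ of finite length, a complete resolution
$T_M=(T\otimes_kM,\delta)$ over $R$.
\item Cocycles $\partial_i\in E^1$, defined by
$\delta\equiv d+\sum_i\partial_i\otimes f'_i$ modulo $\fm'^2$.
\item For each homogeneous linear form $\lambda$ on $I'/\fn'I'$, a cocycle
$u_\lambda=\lambda(\tilde\delta^2)\in E^2$, where $\tilde\delta\in E\hot P'$
lifts $\delta$. Its class does not depend on the lift.
\end{itemize}

\begin{lemma}\label{lem:deformation}
\leavevmode
\begin{enumerate}
\item The minimal complete resolution $T'$ of $k$ over $R'$ has a deformation
$\delta'$ with $T'_M\simeq M$ naturally in $M$. Its cocycles $\partial_i$
represent a basis of $\Ext^1_{R'}(k,k)$. For $f\in R'$, the element
$f\otimes1-1\otimes f$ lies in the image of $[\delta',-]$.
\item There are a deformation $\delta$ of $T$ and an exact equivalence
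$\Theta\colon\Dsg(R')\to\Dsg(R)$, commuting with twists, such that
$T_M\simeq\Theta(M)$ naturally in $M$. The resulting isomorphism
$\hUp\simeq H(E)$ takes the classes $\partial_i$ and $u_\lambda$ of $\delta'$
to those of $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal T$ be the minimal complete resolution of the diagonal
module $R'$ over the Gorenstein ring $R'\otimes_kR'$. In very negative
degrees it agrees with a free resolution $\mathcal F$ of $R'$, whose cycle
modules are flat over the second factor. So every cycle module of
$\mathcal T$ has finite flat dimension over that factor, necessarily at most
$n+1$. Each is an $(n+1)$-st syzygy of another, so all are flat.

Hence $\mathcal T\otimes_{R'}M$ is acyclic. It is a complete resolution of
$M$, because $\mathcal F\otimes_{R'}M$ is a free resolution of $M$. Take
$T'=\mathcal T\otimes_{R'}k$. After a choice of bases, the differential of
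$\mathcal T$ is a deformation $\delta'$ of $T'$. Modules $M$ of length two
show that the $\partial_i$ are, up to sign, the extension classes dual to
the $f_i'$. Finally, $f\otimes1-1\otimes f$ kills the diagonal module, so it
is null-homotopic on $\mathcal T$.

(b) The functor $\Phi$ commutes with Serre functors, hence with twists by
Lemma \ref{lem:orlov}. Let $\cM$ be a cofibrant dg bimodule representing
$\Phi$, and let $\sigma$ twist both arguments of a bimodule by $(1)$. There
is thus a quasi-isomorphism $\cM\to\sigma\cM$. Replace $\cM$ by the
telescope of
\[
 \cdots\to\sigma^{-1}\cM\to\cM\to\sigma\cM\to\cdots,
\]
which is strictly isomorphic to its image under $\sigma$. Then
$B=\bigoplus_j\cM(T,T'(j))$ is a weight-graded dg $E'$-$E$-bimodule, where
$E'$ is the endomorphism algebra of $T'$. The isomorphism $T\simeq\Phi(T')$
is represented by a cocycle in $B^0_0$, and acting on this cocycle gives
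quasi-isomorphisms $E'\to B\leftarrow E$.

The homotopy fibre product $E''=E'\oplus B[-1]\oplus E$ is a dg algebra of
triangular matrices. Its projections to $E'$ and $E$ are surjective
quasi-isomorphisms of weight-graded dg algebras. The element
$\tau'=\delta'-d'$ satisfies the Maurer--Cartan equation. As the kernel of
$E''\to E'$ is acyclic, $\tau'$ lifts to a Maurer--Cartan element $\tau''$ of
$E''\hot\fm'$, by induction on the weight in $R'$. Let $\tau$ be its image
in $E\hot\fm'$, and put $\delta=d+\tau$.

By Lemma \ref{lem:length}, $\Dsg(R')$ and $\Dsg(R)$ are the categories of
perfect graded dg modules over $E'$ and $E$. Define $\Theta$ by extension of
scalars along $E'\leftarrow E''\to E$. Both $T'_M$ and $T_M$ are induced
from the module $E''\otimes_kM$ twisted by $\tau''$. The classes $\partial_i$
and $u_\lambda$ are also induced from $E''$: they come from the linear term
of $\tau''$ and from the curvature of a lift of $\tau''$ to $P'$.
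\end{proof}

Fix $\delta$ as in (b) and identify $H(E)$ with $\hUp$. Note that
$(T',\delta')$ is a special case, with $\Phi=\Theta=\id$. Let $\bE$ be the dg
algebra $(E\hot R',[\delta,-])$. It is complete for the filtration by the
ideals $\bE_{\ge b}=E\hot R'_{\ge b}$, and
\begin{equation}\label{eq:pieces}
 H^i(\bE_{\ge b}/\bE_{\ge b+1})_j=\hUp^{i}_{j-b}\otimes R'_b.
\end{equation}
Elements of $R$ and of $R'$ are central cocycles of $\bE$. We say that
$f\in\fm$ \emph{matches} $f'\in\fm'$ if $f-f'=[\delta,\bh]$ for some
$\bh\in\bE$. Matching is compatible with sums and products. Since $f-f'$ is
central, $[\bh,-]$ anticommutes with $[\delta,-]$. Likewise, the constant
term $h$ of $\bh$ induces an odd derivation $[h,-]$ of $\hUp$.

\begin{lemma}\label{lem:derivations}
Let $p\in\{0,1\}$. For each $i\le n+p+1$, suppose that $j_i'<\min\{e',s'\}$
and that some element of $R$ matches $f_i'$, with associated derivation
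$D_i$. If $0<j<e'+p$ and $\zeta\in\hUp^{-p}_j$ is killed by all these $D_i$,
then $\zeta=0$.
\end{lemma}

\begin{proof}
Reducing the matching equation modulo $\fm'^2$ gives $D_i\partial_i=-1$ and
$D_i\partial_l=0$ for all $l\ne i$. Suppose that $\zeta\ne0$. By Serre
duality and Lemma \ref{lem:stable}(b), there is a product $\partial_J$ of
$n+p$ of the classes $\partial_l$ with $\partial_J\zeta\ne0$ in
$\hUp^n_{-1}$. Choose $i\le n+p+1$ outside $J$. Then
$D_i(\partial_i\partial_J\zeta)=-\partial_J\zeta\ne0$. But
$\partial_i\partial_J\zeta$ lies in $\hUp^{n+1}_{-1-j_i'}$, which is dual to
$\hUp^{-1}_{j_i'}$ and so vanishes by \eqref{eq:vanishing}.
\end{proof}

\begin{lemma}\label{lem:generators}
Let $m_0=\min\{e-1,e'-1,t,t'\}$. The rings $R$ and $R'$ have the same number
of generators in each weight $j\le m_0$. The generators of $R'$ can be
chosen so that $f_i$ matches $f_i'$ whenever $j_i\le m_0$.
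\end{lemma}

\begin{proof}
We use induction on $j$, for $\Phi$ and $\Phi^{-1}$ simultaneously.

\smallskip\noindent
\emph{Step 1: Every $f\in R_j$ matches some $f'\in R'_j$.}
The class of $f\cdot\id_T$ in $\hUp^0_j$ vanishes. For $j<t'$ this follows
from \eqref{eq:vanishing}. For $j=t'$, Lemma \ref{lem:weights}(a) gives
$j'_{n+1}<j$, so $f_1',\dots,f'_{n+1}$ are already matched. Their
derivations kill the class of the central element $f$, and Lemma
\ref{lem:derivations} applies with $p=0$.

For $i=0$ and $b>0$, the group \eqref{eq:pieces} vanishes unless $b=j$, in
which case it is $1\otimes R'_j$. Subtracting coboundaries successively, we
find $f'$.

\smallskip\noindent
\emph{Step 2: If $f\notin\fm^2$, then $f'\notin\fm'^2$.}
Otherwise we subtract from $f$ a polynomial in the generators already
matched, and so may assume $f'=0$. Then $f=[\delta,\bh]$. The element $\bh$
gives null-homotopies of $f$ on the complexes $T_M$, strictly natural in $M$.
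Hence, for each homomorphism $\alpha$ of $R'$-modules of finite length,
\[
 \Theta(\alpha)\otimes K(f)\simeq\Theta(\alpha)\oplus\Theta(\alpha)(-j)[1].
\]
By Lemma \ref{lem:length}, it follows that $-\otimes K(f)$ preserves the
radical of the Krull--Schmidt category $\Dsg(R)$.

As $f\notin\fm^2$, there is an extension $0\to k(-j)\to Q\to k\to0$ of
$R$-modules with $fQ\ne0$. Let $\beta\colon k\to k(-j)[1]$ be its class. We
have $k\otimes K(f)=k\oplus k(-j)[1]$. The component $k(-j)[1]\to k(-j)[1]$
of $\beta\otimes K(f)$ is the connecting map in Koszul homology, which is a
nonzero scalar. So $\beta$ is not in the radical. Since $k$ is
indecomposable, $\beta$ is invertible in $\Dsg(R)$. Its inverse lies in
$\hU^{-1}_j$, which is zero by \eqref{eq:vanishing}. This is a contradiction.

\smallskip
By the two steps, the generators of $R$ of weight $j$ match elements that
are linearly independent modulo $\fm'^2$. The same argument for $\Phi^{-1}$
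shows that these elements form a basis of $(\fm'/\fm'^2)_j$.
\end{proof}

\begin{corollary}\label{cor:generators}
Assume $e\le e'$. Then one of the following holds.
\begin{enumerate}
\item Both rings are hypersurfaces, and every $f_i$ is null-homotopic on $T$.
\item Neither ring is a hypersurface. They have the same number $r$ of
generators of weight less than $e$, and $f_i$ matches $f_i'$ for $i\le r$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:length} and \ref{lem:stable}(c), $R$ is a hypersurface if
and only if $\sum_j\dim\Hom(A,B(j)[i])$ is bounded in $i$ for all
$A,B\in\Dsg(R)$. This condition is preserved by $\Phi$. For a hypersurface
all $j_i$ are less than $e$, since every variable occurs in the equation of
an isolated singularity.

If $m_0=e-1$, we are done by Lemma \ref{lem:generators}. Otherwise
$m_0=\min\{t,t'\}<e$. Apply Lemma \ref{lem:weights}(a) to a ring attaining
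this minimum. It shows that the first $n+1$ generators have weights less
than $m_0$, so they are matched and $t=t'=m_0$. Now (a) follows from Lemma
\ref{lem:derivations} with $p=0$, and (b) from Lemma \ref{lem:weights}(b).
\end{proof}

For the rest of this section, assume that $e\le e'$ and that (b) holds, with
$f_i-f_i'=[\delta,\bh_i]$. Choose $0\ne q\in I_e$. It is a polynomial in
$x_1,\dots,x_r$, and we write
\[
 q(x)-q(x')=\sum_{i\le r}q_i(x,x')(x_i-x_i')
\]
with $q_i$ homogeneous.

\begin{lemma}\label{lem:relation}
One has $q(f')=0$ in $R'$; in particular $e'=e$. Moreover,
$\sum_iq_i(f,f')\bh_i=[\delta,\bh]$ for some $\bh\in\bE^{-2}_e$.
\end{lemma}

\begin{proof}
Put $c=\sum_iq_i(f,f')\bh_i\in\bE^{-1}_e$. Then
$[\delta,c]=-q(f')\in\bE_{\ge e}$. We claim that, for $0\le b\le e$, the
element $c$ differs by a coboundary from some $c_b\in\bE_{\ge b}$. Given
$c_b$ with $b<e$, its leading term has a class
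$\zeta\in\hUp^{-1}_{e-b}\otimes R'_b$, and we must show that $\zeta=0$.

By \eqref{eq:vanishing}, we may assume $e-b\ge s'$. Then Lemma
\ref{lem:weights}(c) applies to $R'$. With $w=j'_{n+2}$, it gives
$2w\le s'\le e$, so that $r\ge n+2$. It also gives $j_i\le w$ for $i\le r$.
The exterior power $\Lambda^{n+2}(\fm'/\fm'^2)$ begins in weight
$s'+w+1>2w+1$. Hence $\hUp^{-2}_j=0$ for $j\le2w$, by Lemma
\ref{lem:stable}. By \eqref{eq:pieces}, the cocycles $[\bh_i,\bh_l]$ are
coboundaries. So are the elements $[\bh_i,c]$, and therefore
\[
 [\bh_i,c_b]=[\delta,y_i]\qquad\text{with}\quad y_i\in\bE^{-3}_{e+j_i}.
\]

We can take $y_i\in\bE_{\ge b}$. This is clear for $b=0$. If $b>0$, then
$e'>s'$, so $w<n$ and $j'_{n+3}\ge e'$. Thus $\Lambda^{n+3}(\fm'/\fm'^2)$
has weights at least $e'+n+2$, and Lemma \ref{lem:stable} gives
$\hUp^{-3}_j=0$ for all $j<e'+n$. As $e+j_i<e'+n$, the cocycle $y_i$ of
$\bE/\bE_{\ge b}$ is a coboundary, which we subtract.

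Passing to leading terms now gives $(D_i\otimes1)\zeta=0$ for all $i\le r$.
Lemma \ref{lem:derivations} with $p=1$ shows that $\zeta=0$, which proves
the claim.

The leading term of the equation $[\delta,c_e]=-q(f')$ says that
$1\otimes q(f')$ vanishes in $\hUp^0_0\otimes R'_e$. Hence $q(f')=0$. So
$c_e$ is a cocycle of $\bE_{\ge e}$, and it is a coboundary by
\eqref{eq:pieces} and Lemma \ref{lem:stable}(a).
\end{proof}

Thus $q(x')$ is a minimal generator of $I'$. Choose a homogeneous linear
form $\lambda$ on $I'/\fn'I'$ with $\lambda(q)=-1$. Put $u=u_\lambda$ and
$p_i=q_i(x,0)\in(x_1,\dots,x_r)$, so that $q=\sum_ip_ix_i$. Let $h_i$ and $h$
be the constant terms of $\bh_i$ and $\bh$.

\begin{corollary}\label{cor:weyl}
There are $\kappa_i,\kappa\in E$ such that
\begin{gather}
 [d,h_i]=f_i,\qquad [d,h]=\sum_ip_ih_i,\label{eq:homotopies}\\
 [d,u]=0,\qquad [u,h_i]=[d,\kappa_i],\qquad
 [u,h]=1+\sum_ip_i\kappa_i+[d,\kappa].\label{eq:weyl}
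\end{gather}
\end{corollary}

\begin{proof}
Choose lifts to $E\hot P'$. They satisfy
\[
 [\tilde\delta,\tilde\bh_i]=f_i-x_i'+\epsilon_i,\qquad
 [\tilde\delta,\tilde\bh]=\sum_iq_i(f,x')\tilde\bh_i+\epsilon,
\]
with $\epsilon_i,\epsilon\in E\hot I'$. The constant terms give
\eqref{eq:homotopies}. Applying $[\tilde\delta,-]$, we obtain
\[
 [\tilde\delta^2,\tilde\bh_i]=[\tilde\delta,\epsilon_i],\qquad
 [\tilde\delta^2,\tilde\bh]=-q(x')+\sum_iq_i(f,x')\epsilon_i
 +[\tilde\delta,\epsilon].
\]
Now apply $\lambda$, and set $\kappa_i=\lambda(\epsilon_i)$ and
$\kappa=\lambda(\epsilon)$.
\end{proof}

\section{The residue field}

In the next two lemmas, $R$ is not a hypersurface, and $T$ is any minimal
complete resolution whose endomorphism algebra $E$ has elements satisfying
\eqref{eq:homotopies} and \eqref{eq:weyl}. Let $F$ be the minimal free
resolution of $k$, and let $F_{\le m}$ be its subcomplex
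$F_m\to\dots\to F_0=R$. We call $T$ \emph{split} if, for every $m$, the unit
$R\to E$ extends to an $R$-linear chain map $F_{\le m}\to E$. Equivalently,
every map $T\to F_{\le m}\otimes_RT$ has a left inverse in $\Dsg(R)$. For
example, the complete resolution of $k$ is split, because
$F_{\le m}\otimes_Rk$ has zero differential.

\begin{lemma}\label{lem:split}
Suppose that every class of positive weight in $H(E)$ is killed by right
multiplication by a power of $u$. Then $T$ is split.
\end{lemma}

\begin{proof}
Consider the dg $E$-bimodule $C=\Hom_R(F_{\le m}/R,E)$, on which $R$ acts
centrally. The composite $F_1\to R\to E$ is a cocycle $\gamma\in C^1_0$ that
commutes with $E$. The unit extends to $F_{\le m}$ if and only if $\gamma$
is a coboundary.

By induction on $m$, the class of $\gamma$ comes from the sub-bimodule
$\Hom_R(F_m,E)$. The generators of $F_m$ have positive weights, so this
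class is given by finitely many classes of positive weight in $H(E)$. Hence
$u^a\gamma=\gamma u^a$ is a coboundary for some $a\ge0$. We show that $a$
can be lowered if it is positive.

Since $p_i\in(f_1,\dots,f_r)$, there are $\eta_i\in E^{-1}$ with
$[d,\eta_i]=p_i$. By \eqref{eq:homotopies}, the formula
\[
 D(y)=[h,y]-\sum_i\eta_i[h_i,y]
\]
defines chain maps on $E$ and on $C$, and $D(u^a\gamma)=D(u^a)\gamma$. For
$y\in E$ write $y^{(a)}=\sum_{l=0}^{a-1}u^lyu^{a-1-l}$. By \eqref{eq:weyl},
\[
 [h_i,u^a]=-[d,\kappa_i^{(a)}],\qquad
 [h,u^a]=-au^{a-1}-\sum_ip_i\kappa_i^{(a)}-[d,\kappa^{(a)}].
\]
Consequently
\[
 D(u^a)=-au^{a-1}-\Bigl[d,\ \kappa^{(a)}+\sum_i\eta_i\kappa_i^{(a)}\Bigr].
\]
So $u^{a-1}\gamma$ is a coboundary, and by iteration so is $\gamma$.
\end{proof}

For a minimal complex $C$ of finitely generated free $R$-modules, put
$V(C)=\Hom_R(C,k)$. This is the union of the spaces $\Ext_R(C^{\le p},k)$,
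where the brutal truncations $C^{\le p}$ are quotients of $C$. It is
therefore a left $U$-module, functorially in $C$. If $u$ acts on $C$, then it
acts $U$-linearly on $V(C)$ by precomposition. We let $W(C)$ be the quotient
of $V(C)$ by the elements killed by a power of $u$.

\begin{lemma}\label{lem:recognition}
If $T$ is split, then $W(T)$ is a free $U$-module of finite rank. Any
homogeneous lift of a homogeneous basis to $V(T)$ defines an isomorphism in
$\Dsg(R)$ from $T$ to a direct sum of objects $k(j)[i]$.
\end{lemma}

\begin{proof}
Write $V=V(T)$ and $W=W(T)$. Each $V^p$ is finite-dimensional.

\smallskip\noindent
\emph{Step 1: Operators on $V$.}
Precomposition reverses products, so \eqref{eq:weyl} gives $[h,u]=1$ on $V$.
Since $I$ is not principal, there are a homogeneous linear form $\mu$ on
$I/\fn I$ and a homogeneous $q^\sharp\in I$ with $\mu(q)=0$ and
$\mu(q^\sharp)=1$.

Given a minimal complex $C$, lift its differential to matrices $\tilde d$
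over $P$, and apply $\mu$ to the entries of $\tilde d^2$. This defines an
operator $\chi$ of degree $2$ on $V(C)$. If $\tilde\psi$ lifts a chain map
of minimal complexes, then $[\tilde d,\tilde\psi]$ has entries in $I$, so
$[\tilde d^2,\tilde\psi]$ has entries in $\fn I$. Thus $\chi$ is natural in
$C$. In the same way, \eqref{eq:homotopies} gives
$[\tilde d^2,\tilde h]\equiv q$ modulo $\fn I$.

Write $q^\sharp=\sum_{i\le N}p_i^\sharp x_i$. A chain map $F_{\le2}\to E$
extending the unit supplies elements $h_i^\sharp,h^\sharp$ satisfying
\eqref{eq:homotopies} for the $p_i^\sharp$. Altogether, on $V$ we have
\[
 [h,u]=1,\qquad[\chi,u]=[\chi,h]=0,\qquad[h^\sharp,\chi]=1.
\]

\smallskip\noindent
\emph{Step 2: $W$ is bounded below, and $W^p=V^p$ for $p\gg0$.}
Let $a,b$ be operators on $V$ of degrees $2,-2$ with $[b,a]=1$. If
$0\ne v\in V^p$ and $av=0$, then $ab^mv=-mb^{m-1}v$. So $b^mv$ is a nonzero
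eigenvector of $ab$ with eigenvalue $-m-1$. For $p\ge0$ and
$m=\lfloor p/2\rfloor$, it lies in the finite-dimensional space
$V^0\oplus V^1$. Hence $a$ is injective in all sufficiently high degrees.
By duality, it is surjective in all sufficiently low degrees.

This applies to $u$ and to $\chi$. In particular $W^p=V^p$ for $p\gg0$. The
operators $u,h,\chi$ descend to $W$, where $u$ is injective. The operator
$\chi$ is injective on $W$ too, since it commutes with $u$ and is injective
in high degrees.

Fix $p\ll0$. Then $u^m\colon W^{p-2m}\to W^p$ is bijective for all $m\ge0$.
The operator $\theta=uh$ satisfies $\theta u=u(\theta+1)$, so its spectra on
$W^{p-2m}$ and $W^p$ differ by $m$. They are disjoint for large $m$. But
$\chi^m\colon W^{p-2m}\to W^p$ is injective and commutes with $\theta$.
Therefore $W^p=0$.

\smallskip\noindent
\emph{Step 3: $W$ is free.}
Choose $p_0$ with $W^{<p_0}=0$, and put $T_+=T^{\le-p_0}$. The chain map $u$
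acts on $T_+$ and on tensor products with $T$ or $T_+$. The
quasi-isomorphism $F\otimes_RT_+\to k\otimes_RT_+$ identifies
$V(F\otimes T_+)$ with the free $U$-module on $V^{\ge p_0}$, with $u$ acting
through $V^{\ge p_0}$. Hence $W(F\otimes T_+)$ is free. As a $k[u]$-module,
$V(F_{\le m}\otimes T)$ is $U^{\le m}\otimes V$, and similarly for $T_+$. So
the $U$-linear maps
\[
 W(F\otimes T_+)\longrightarrow W(F_{\le m}\otimes T_+)
 \longrightarrow W(F_{\le m}\otimes T)
\]
are bijective in degrees at most $m+p_0$.

As $T$ is split, a chain map $F_{\le m}\otimes T\to T$ induces a section of
the restriction $V(F_{\le m}\otimes T)\to V$. This section commutes with $U$
and with $\chi$. By Step 2, $\chi$ is locally nilpotent on the kernel of
$V\to W$. It is injective on $W(F_{\le m}\otimes T)$, which has a finite
$\chi$-stable filtration whose quotients are copies of $W$. So the section
descends, and $W$ is a direct summand of $W(F_{\le m}\otimes T)$. Thus
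$\Tor_1^U(k,W)$ vanishes in degrees at most $m+p_0$, for every $m$. Since $U$
is connected and $W$ is bounded below, $W$ is free.

\smallskip\noindent
\emph{Step 4: Conclusion.}
Lift a homogeneous basis of $W$ to elements $v_\alpha\in V^{\ge p_0}$. There
are finitely many in each degree, and they define a chain map
$T_+\to\bigoplus_\alpha k(j_\alpha)[i_\alpha]$. By Step 2, it induces a
bijection on $\Ext^p_R(-,k)$ for $p\gg0$. Its cone is bounded above, with
finitely generated cohomology modules, so it is perfect. As $T_+$ has bounded
cohomology, the sum is finite. Finally, $T_+$ represents $T$ in $\Dsg(R)$.
\end{proof}

\begin{theorem}\label{thm:residue}
For $\Phi$ as in Section \ref{sec:relation}, one has $\Phi(k)\simeq k(j)[i]$
for some integers $i,j$.
\end{theorem}

\begin{proof}
Replacing $\Phi$ by its inverse if necessary, assume $e\le e'$. As
$T=\Phi(k)$ is indecomposable, it suffices to show that $T$ is a summand of a
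finite sum of objects $k(j)[i]$. We follow the two cases of Corollary
\ref{cor:generators}.

In case (a), let $M$ be a maximal Cohen--Macaulay module representing $T$,
and let $K=K(f_1,\dots,f_N)$. Then $T$ is a summand of $K\otimes_RM$ in
$\Dsg(R)$. Since $M$ has projective dimension one over $P$, this dg
$K$-module has cohomology only in degrees $-1$ and $0$. A cycle spanning
$H^{-1}(K)$ defines a quasi-isomorphism to $K$ from the exterior algebra on
one generator. So $K\otimes_RM$ is classified by a linear map
$H^0(-e)\to H^{-1}$, and it is a sum of twists of $k$, $k[1]$ and $K$. As $K$
is perfect over $R$, we are done.

In case (b), choose $q$ and $\lambda$ as in Section \ref{sec:relation}. Lemma
\ref{lem:relation} and Corollary \ref{cor:weyl} apply to $(T,\delta)$. They
also apply to $(T',\delta')$, with the same $q$ and $\lambda$, because there
each $f_i'$ matches itself. By Lemma \ref{lem:deformation}(b), the two
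resulting classes $u\in\hUp$ are equal.

The complex $T'$ is split, and $V(T')=\hUp$, with $u$ acting by right
multiplication. By Lemma \ref{lem:recognition}, the $U'$-module $W(T')$ is
generated by one isomorphism $k\to k(j)[i]$. Here $i=j=0$, by Lemma
\ref{lem:stable}(c). So $W(T')$ vanishes in positive weights. In other words,
every class of positive weight in $\hUp=H(E)$ is killed by a power of $u$.
Lemma \ref{lem:split} now shows that $T$ is split, and Lemma
\ref{lem:recognition} applied to $T$ completes the proof.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\cA_Y\ne0$, we have $\dim Y\ge1$. By Lemma \ref{lem:dimension}, $n$ is
contracting for $\cA_X\simeq\cA_Y$, so $\dim Y\le n$. If $Y$ is Fano, the
reverse inequality holds by symmetry. In either case $\dim Y=n$, and the same
lemma shows that $Y$ is Fano.

By Lemma \ref{lem:orlov} and Theorem \ref{thm:residue}, there are $m,l$ such
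that $\Psi=S_Y^{-m}\circ\Phi[-l]$ sends $G_X$ to $G_Y$. The dg category
$\Db(X)$ is the gluing of $\cA_X$ and $\langle\OO_X\rangle$ along the
$\cA_X$-module $\RHom(-,\OO_X)\simeq\RHom(-,G_X)$, and likewise for $Y$; see
\cite[Section 4]{KL} and \cite[Section 5]{Ma}. So $\Psi$ extends to an
enhanced equivalence $\Db(X)\to\Db(Y)$ sending $\OO_X$ to $\OO_Y$.

This extension is given by a kernel \cite[Theorem 8.15]{Toen}. By \cite{BO},
an equivalence between derived categories of Fano manifolds is composed of an
isomorphism $\varphi\colon X\to Y$, a twist by a line bundle, and a shift.
Hence the kernel is a shifted line bundle on the graph of $\varphi$. As
$\OO_X$ is sent to $\OO_Y$, the line bundle and the shift are trivial. Thus
$\Psi\simeq\varphi_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perry}]
The category $\cA_X$ is zero only for a point, so Lemma \ref{lem:dimension}
gives $\dim X=\dim Y$. There is nothing to prove in dimension at most one,
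and Theorem \ref{thm:main} applies in dimension at least three. For surfaces,
$K_0(\cA_X)$ has rank $11-K_X^2$, so $X$ and $Y$ have the same degree. In
degree at least three the anticanonical bundles are very ample, and
\cite[Corollary 1.3]{Ma} applies. In degrees two and one, the surfaces are
quartics in $\PP(1,1,1,2)$ and sextics in $\PP(1,1,2,3)$. These are covered by
\cite[Theorem 1.1]{Lin}: smooth weighted hypersurfaces of a given degree,
prime to the sum of the weights, are isomorphic if their Kuznetsov components
are Fourier--Mukai equivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
The Serre functor and the shift are central, so
$(\varphi,m,l)\mapsto S_X^m\varphi_*[l]$ is a homomorphism. It is surjective
by Theorem \ref{thm:main}. Suppose that $R$ is not a hypersurface and that
$(\varphi,m,l)$ lies in the kernel. Evaluating on $G_X$ gives
$k(-m)[mn+l]\simeq k$, so $m=l=0$ by Lemma \ref{lem:stable}(c). Evaluating on
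the ideal sheaves of points then gives $\varphi=\id$.
\end{proof}

\section{Further directions}\label{sec:further}

The natural common extension of Theorem \ref{thm:main} and
\cite[Theorem 1.2]{Ma} is the following statement, which we have not proved.

\begin{conjecture}
Let $\mathcal E_X$ and $\mathcal E_Y$ be exceptional coherent sheaves on
smooth complex Fano manifolds $X$ and $Y$ of dimension at least three. An
enhanced equivalence $\mathcal E_X^\perp\simeq\mathcal E_Y^\perp$ implies
$X\simeq Y$.
\end{conjecture}

In this setting the ring $R$ is replaced by the noncommutative dg algebra
$\bigoplus_{m\ge0}\RHom(\mathcal E_X,\mathcal E_X\otimes L^m)$. Lemma
\ref{lem:stable}(b) is then unavailable, and a minimal relation of $R$ need
not remain minimal.

A second question is whether Theorem \ref{thm:main} holds with no condition
on $Y$ beyond the exceptionality of $\OO_Y$. By Lemma \ref{lem:dimension},
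what remains is to exclude an equivalence $\OO_X^\perp\simeq\OO_Y^\perp$ in
which $X$ is Fano, $Y$ is not Fano, and $\dim Y<\dim X$.

\end{document}
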